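\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Sob}{\mathrm{S}}
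\newcommand{\Res}{\mathrm{R}}

\begin{document}
\title[Arbitrarily slowly decaying random potentials]{Absolutely continuous spectrum for random Schr\"odinger operators with arbitrarily slowly decaying potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82B44, 47B80, 81Q10, 60G42.}

\begin{abstract}
We show that in dimensions $d\geq3$ a random potential on $\Z^d$ needs no rate of decay to preserve absolutely continuous spectrum. If its profile tends to zero and varies slowly, for example like $1/\log\log|x|$, then almost surely the spectrum is purely absolutely continuous on the whole band $(-2d,2d)$. An arbitrary deterministic potential of smaller order may be added. In particular, every potential that vanishes at infinity acquires purely absolutely continuous spectrum in the band when a suitable noise, also vanishing at infinity, is added to it. These results follow from a Green function estimate for weak non-stationary disorder that holds uniformly up to the real axis.
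\end{abstract}

\maketitle

\section{Introduction and main result}

Let $H_0$ be the adjacency operator on $\ell^2(\Z^d)$, and let $V_\omega(x)=\omega_xv_x$ be the randomization of a deterministic profile $v$. How fast must $v$ decay if $H_0+V_\omega$ is to keep the spectral properties of $H_0$? On $\Z^2$, Bourgain proved almost sure scattering for $v=\langle x\rangle^{-\alpha}$ with $\alpha>1/2$ \cite{B02} and for $v\in\langle x\rangle^{-\delta}\ell^3$ \cite{B03}. Cuenin and Merz \cite{CM} developed his method in the continuum and bounded the eigenvalues of randomized complex potentials in $L^q(\R^d)$, $q<d+1$. These proofs sum the Born series, and a Knapp example shows that the estimates behind them fail for $q>d+1$. Both \cite{B03} and \cite{CM} ask how much further one can go by renormalizing the self-energy.

We address this question for the absolutely continuous spectrum of real lattice potentials in dimensions $d\geq3$. We find that it survives for profiles that lie in no $\ell^q$ with $q<\infty$, and whose decay is as slow as one likes. Our operators have the form
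\[
H=H_0+U+V_\omega,\qquad V_\omega(x)=\omega_xv_x,
\]
with $U$ real and deterministic. We fix $\vartheta\in(0,1)$ and $K_0>0$ and assume the following.
\begin{enumerate}[({A}1)]
\item The $\omega_x$ are independent and real, with mean zero and variance one. They satisfy $|\omega_x|\leq K_0$ and have densities bounded by $K_0$.
\item $v_x>0$, and $|v_x-v_y|\leq\exp(-v_x^{-\vartheta})$ for all neighbors $y$ of $x$.
\item $|U_x|\leq v_x^{2+\vartheta}$.
\end{enumerate}
The $\omega_x$ need not have the same law, and $U$ needs no regularity. We write $m(z)=\langle\delta_0,(H_0-z)^{-1}\delta_0\rangle$. The first theorem assumes smallness but no decay.

\begin{theorem}\label{thm1}
Let $d\geq3$, let $I\subset(-2d,2d)$ be a compact interval, and let $\eps>0$. There is $\lambda_0=\lambda_0(d,I,\eps,\vartheta,K_0)>0$ such that, if \textup{(A1)--(A3)} hold and $\sup v\leq\lambda_0$, then
\begin{equation}\label{locallaw}
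\PP\big(|\langle\delta_x,(H-z)^{-1}\delta_x\rangle-m(z)|>\eps\big)\leq\eps
\end{equation}
for all $x\in\Z^d$, $\re z\in I$ and $0<\im z\leq\lambda_0$. Moreover, almost surely $I\subset\sigma_{\rm ac}(H)$ and $H$ has no singular spectrum in $I$.
\end{theorem}

When the profile tends to zero, no smallness is needed and the whole band is covered.

\begin{theorem}\label{thm2}
Let $d\geq3$ and assume \textup{(A1)}. Suppose that $v_x\to0$ as $|x|\to\infty$, that $v>0$, and that \textup{(A2)}, \textup{(A3)} hold outside a finite set. Then almost surely $\sigma_{\rm ac}(H)=[-2d,2d]$, and the spectrum of $H$ in $(-2d,2d)$ is purely absolutely continuous.
\end{theorem}

\begin{corollary}\label{cor3}
Let $d\geq3$ and $\eps>0$, and let $U$ be any real potential that tends to zero at infinity. There is a profile $0<v\leq\eps$, tending to zero, such that the conclusion of Theorem~\ref{thm2} holds for $H_0+U+V_\omega$ whenever $\omega$ satisfies \textup{(A1)}.
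\end{corollary}

\begin{proof}
Take $v_x=h(|x|)$, with $h$ piecewise linear, $h(r_k)=2^{-k}\eps$ and $r_0=0$. If $r_k$ grows fast enough, then (A2) and (A3) hold outside a finite set.
\end{proof}

\begin{remark}
Condition (A2) allows constant profiles. Outside a finite set it also allows $(\log|x|)^{-\beta}$ for any $\beta>0$ (take $\vartheta<1/\beta$), as well as $1/\log\log|x|$ and further iterates. The theorems do not cover power laws, irregular profiles, singular distributions or the continuum.
\end{remark}

\begin{remark}
The restriction on the dimension is necessary in Theorem~\ref{thm1}. For constant $v$ and uniformly distributed $\omega_x$ the spectrum is pure point when $d=1$, and according to \cite{OA2} also when $d=2$. Randomness matters as well. In the continuum, Becker and Yang \cite{BY} constructed deterministic potentials that satisfy Simon's weighted $L^2$ condition and have pure point spectrum.
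\end{remark}

\begin{remark}
The closest earlier work concerns the stationary model, in which $v$ is constant, $U=0$ and the $\omega_x$ have the same law. The preprint \cite{OA1} obtains purely absolutely continuous spectrum for the uniform law and $d\geq3$, on one interval near the lower band edge. Yang and Yin \cite{YY} treat the whole bulk on tori whose size is polynomial in the inverse coupling. They also report a result of Barez and Long, covering all compact subintervals of the band for Gaussian disorder on $\Z^3$. Theorem~\ref{thm1} contains the stationary model throughout the bulk, for all $d\geq3$ and all laws in (A1), but we claim no priority for that case. The point here is that stationarity is not needed. The argument of \cite{OA1} controls half of the sites of a large torus and concludes by ergodicity. For a decaying profile one has to control a prescribed site, as in \eqref{locallaw}.
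\end{remark}

The proof does not expand the resolvent. We replace each random variable by a complex absorbing potential, which we call a probe. It is the coherent potential of Soven \cite{So}, that is, the local self-energy. We then restore the true values one site at a time. The numbers $|G_{xy}|^2$ define an electrical network on the probes. Restoring a site acts on this network, up to a martingale error, by eliminating a vertex. Since the network is transient, the remaining probes interact more and more weakly. In rare regions the martingale estimates fail. We leave these regions untouched until they have become perturbations of comparatively low rank.

Much of this outline appears in \cite{OA1}. That paper trades damping for randomness, controls the network Laplacian together with the entrywise square of $G$ and the fourth moments of its rows, resets the self-energy, and clears exceptional regions by means of leverage scores. Some of these quantities go back to Black, Drogin and Hern\'andez \cite{BDH}. Our implementation differs in three ways. First, we keep whole variables hidden on a sparser and sparser set, instead of revealing binary digits everywhere. This admits general laws, and it lets us treat the network by the approximate Gaussian elimination of Kyng and Sachdeva \cite{KS}. Second, the geometry enters only through local Sobolev and connectivity conditions. These can be glued, as in the multiscale analysis of Fr\"ohlich and Spencer \cite{FS}, and different regions may enter the induction at different scales. Third, exceptional regions are removed by a deterministic determinant argument. We use no result from \cite{OA1,YY}.

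\subsection*{Notation}
Constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on $d,I,\vartheta,K_0$. They never depend on $\im z$. We write $|x|$ for the maximum norm and $B(x,r)$ for the lattice cube of radius $r$. A set is $r$-separated if its points have mutual distances at least $r$. Functions are identified with diagonal matrices. For a symmetric matrix $D$ we put $D(f,h)=\sum D_{xy}f_xh_y$ and $D(f)=D(f,f)$, and $\Sc_{X'}D$ is the Schur complement onto the index set $X'$. If $D>0$, then $(\Sc_{X'}D)(f)$ is the minimum of $D$ over all extensions of $f$, and $(\Sc_{X'}D)^{-1}$ is a submatrix of $D^{-1}$. A bound $\re\Psi\geq c>0$ passes to the Schur complements of $\Psi$.

We work in finite cubes $\Lambda$ and put $v_*=\min_\Lambda v$. There is a large parameter $\cL$ such that $|\Lambda|$, $1/v_*$ and the parameters $1/\delta$, $S$, $\xi$ introduced below are at most $\e^{\cL}$. We write $a\lessapprox b$ for $a\leq\cL^Cb$. A quantity is \emph{small} if it is at most $\cL^{-C}$, and \emph{negligible} if it is at most $\e^{-C\cL}$, in both cases with $C$ as large as the argument requires. An event holds \emph{with high probability} (w.h.p.) if its complement has probability $\lessapprox\e^{-\cL}$.

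\subsection*{Organization}
Section~\ref{sec:probes} introduces probes and their network. Section~\ref{sec:random} contains the probabilistic tools, and Section~\ref{sec:decay} the deterministic decay and Sobolev bounds. The main local estimate is Proposition~\ref{prop:flow} in Section~\ref{sec:local}. Section~\ref{sec:defects} deals with exceptional regions. In Section~\ref{sec:global} we carry out the induction on scales and prove both theorems. The appendix constructs the starting point of the induction.

\section{Probes}\label{sec:probes}

Fix $z=E+\I\eta$ with $E\in I$ and $0<\eta\leq\lambda_0$, and write $m=m(z)$ and $V=V_\omega$. Then $|m|\lesssim1$ and $\im m\gtrsim1$. Fix a sufficiently small constant $\eps_0\leq\eps/4$. The number $\lambda_0$ is chosen last.

\subsection{Ward identity}
For $W:\Lambda\to\C$ with $\gamma:=-\im W\geq0$, let
\[
G=(\one_\Lambda H_0\one_\Lambda+U+W-z)^{-1}\quad\text{on }\ell^2(\Lambda).
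\]
This is a symmetric matrix, and we denote its columns by $G_x$. Every site carries a \emph{channel} of weight $\eta$. A site with $\gamma_x>0$ carries a second channel, of weight $\gamma_x$, which we also call $x$. For a channel $c$ of weight $\gamma_c$ located at $y$, put $(J\psi)(c)=\gamma_c^{1/2}\psi(y)$. The resolvent identity gives
\begin{equation}\label{ward}
G^*J^*JG=GJ^*JG^*=\im G .
\end{equation}
Thus $A=JGJ^*$ satisfies $A^*A=\im A$, and so $\|A\|\leq1$. Consequently the matrix
\[
\widehat D_{cc'}=\im A_{cc}\,\delta_{cc'}-|A_{cc'}|^2
\]
has zero row sums. It is the Laplacian of a network, and for real $f$
\begin{equation}\label{dirichlet}
\widehat D(f)=\tfrac12\sum_{c,c'}|A_{cc'}|^2(f_c-f_{c'})^2=\tfrac12\|[A,f]\|_{\rm HS}^2 .
\end{equation}

\subsection{Coherent potentials}
For $|g|\lesssim1$ consider
\[
\tau=\frac{V_x-w}{1+(V_x-w)g}.
\]
By Rouch\'e's theorem, the equation $\E\tau=0$ has a unique solution $w=\varphi_x(g)$ with $|w|\leq v_x$. It is holomorphic in $g$, and $\varphi_x(g)=-v_x^2(g+O(v_x))$. At this value of $w$ put $\alpha_x=\E\tau^2$ and $\beta_x=\E|\tau|^2$. Both equal $v_x^2(1+O(v_x))$. With $\gamma_x=-\im w$ we have
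\[
\partial_w\tau=-(1-g\tau)^2,\qquad\partial_g\tau=-\tau^2,\qquad\im\tau=\gamma_x|1-g\tau|^2-|\tau|^2\im g .
\]
Taking expectations gives
\begin{equation}\label{cpa}
-1/\varphi_x'(g)=1/\alpha_x+g^2,\qquad\gamma_x/\beta_x=\im g-\gamma_x|g|^2 .
\end{equation}

A \emph{probe} is a site at which $W_x=\varphi_x(g_x)$ with $|g_x-m|\leq2\eps_0$. At a probe, $\gamma_x\asymp v_x^2$. A \emph{system} consists of $\Lambda$, $W$ and a set $X$ of probes, called \emph{active}. Its \emph{mismatch} is
\[
\mu=\max_{x\in X}|G_{xx}-g_x| .
\]
The mismatch will always be small, and the system is \emph{tuned} if $\mu=0$. By \eqref{ward}, $\|JG_x\|\asymp1$ for $x\in X$.

Two matrices on $X$ will be important. The first is the restriction $D$ of $\widehat D$ to $X$. It is positive definite, and $D(f)$ is given by \eqref{dirichlet} with $f$ extended by zero. The second is
\[
\Psi_{xy}=-v_x^2\,\delta_{xy}/\varphi_x'(g_x)-v_xG_{xy}^2v_y .
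\]
Schur's test with the weight $v$ gives $\|\Psi\|\lesssim1$. By \eqref{cpa},
\begin{equation}\label{pivots}
\gamma_x^2/D_{xx}=\beta_x+O(\mu v_x^2),\qquad v_x^2/\Psi_{xx}=\alpha_x+O(\mu v_x^2).
\end{equation}

To \emph{reveal} $a\in X$ is to replace $W_a$ by $V_a$ and to remove $a$ from $X$. The new resolvent is
\begin{equation}\label{reveal}
G-t_aG_aG_a^T,\qquad t_a=\frac{V_a-W_a}{1+(V_a-W_a)G_{aa}} .
\end{equation}
Our systems are always constructed without looking at $V|_X$. Given the system, these variables are therefore independent and have their original laws. Hence $|t_a|\lesssim v_a$ and
\begin{equation}\label{moments}
|\E t_a|+|\E t_a^2-\alpha_a|+\big|\E|t_a|^2-\beta_a\big|\lesssim\mu v_a^2 .
\end{equation}

\subsection{Tuning}

\begin{lemma}\label{lem:change}
Change $W$ or $U$ by at most $\sigma\gamma_x$ at each site $x$, where $\sigma\leq c$. Then $D$ changes by a factor $1+O(\sigma)$ as a form, $\Psi$ changes by $O(\sigma)$ in norm, and
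\[
\|J(G'-G)u\|\lesssim\sigma\|JGu\|,\qquad|w^T(G'-G)u|\lesssim\sigma\|JGw\|\,\|JGu\| .
\]
\end{lemma}

\begin{proof}
Write the change as $J^*bJ$, with $b$ diagonal and $\|b\|\leq\sigma$. Then $G'-G=-GJ^*b(1+Ab)^{-1}JG$, which gives the two displayed bounds. The bound for $\Psi$ follows by Schur's test. Finally, $A'=r(1+Ab)^{-1}Ar$ with $r=1+O(\sigma)$ diagonal, so that
\[
[A',f]=r(1+Ab)^{-1}[A,f](1+bA)^{-1}r .
\]
Now use \eqref{dirichlet}.
\end{proof}

\begin{lemma}\label{lem:tune}
Suppose that $\re\Psi\geq1/8$, that $|g-m|\leq3\eps_0/2$ on $X$, and that $\mu$ is small. Then the system can be tuned by changing each $g_x$, $x\in X$, by $O(\cL\mu)$.
\end{lemma}

\begin{proof}
The derivative of the map $W|_X\mapsto(G_{xx}-g_x)_{x\in X}$ is $v^{-1}\Psi v^{-1}$. Divide each row of $\Psi$ by its diagonal entry, which is $1+O(\lambda_0+\mu)$, and call the result $1-T$. Then $\re(1-T)\geq c$. By \eqref{ward}, \eqref{cpa} and $|\alpha_x|\leq\beta_x$,
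\[
\sum_{y\neq x}\gamma_y|G_{xy}|^2\leq\gamma_x/|\alpha_x|+O(\mu).
\]
Hence $\|T\|\leq1+C\mu$ for the norm $\max_x|u_x|v_x/\gamma_x$. In this norm,
\[
\|\e^{-s(1-T)}\|\leq\min(\e^{C\mu s},\e^{C\cL-cs}).
\]
Integrating in $s$, we see that the inverse derivative maps a vector of maximum norm $\mu$ to a change of $W$ of size $O(\cL\mu\gamma_x)$. By Lemma~\ref{lem:change}, the lower bound on $\re\Psi$ persists, up to $O(\cL\mu)$, under such changes. We can therefore integrate the differential equation that moves $G_{xx}-g_x$ linearly to zero in unit time.
\end{proof}

\subsection{Local conditions}
The induction uses the following properties of a system.

\begin{definition}\label{def:conditions}
\begin{enumerate}[(a),leftmargin=*]
\item The system is \emph{strictly $\delta$-spread} if $|G_{xy}|\leq\delta$ for all distinct $x,y\in X$. It is \emph{$\delta$-spread} if this holds outside a symmetric set $\cN$ of \emph{close pairs}, on which $|G_{xy}|\lesssim1$ and
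\[
\max_x\sum_{y:(x,y)\in\cN}v_y^2\leq\delta^4,\qquad\sum_{(x,y)\in\cN}\gamma_x\gamma_y(f_x-f_y)^2\leq\delta^2D(f).
\]
\item It satisfies the \emph{resistance bound} $\Res(\sigma,\kappa)$ if, for all real $\nu$,
\[
D^{-1}(\nu)\leq(1+\sigma)\sum_x\nu_x^2/D_{xx}+\kappa\|\nu\|_1^2 .
\]
\item It satisfies the \emph{Sobolev inequality} $\Sob_q(S)$ if $\|f\|_q^2\leq SD(f)$ for all real $f$. We always take $S\geq1$.
\item It has \emph{range $\xi$} on a cube $\Lambda'\supset X$ if $\xi\geq\cL^2+1/v_*$ and
\[
|G_{xy}|\leq\exp(\xi-|x-y|/\xi),\qquad x\in\Lambda',\ y\in\Lambda .
\]
These entries are then negligible for $|x-y|\geq2\xi^2$.
\item Call $x,y\in X$ \emph{linked} if $-D_{xy}\geq\ell^{-3d}$, and call $x$ a \emph{sink} if $\sum_yD_{xy}\geq\ell^{-3d}$. Let $\Omega_x$ be the set that can be reached from $x$ by links within $B(x,\ell^2)$. The system is \emph{$\ell$-connected} if each $\Omega_x$ either contains a sink or meets every cube $B(y,\ell)$ with $|y-x|\leq10\ell$.
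\end{enumerate}
\end{definition}

Close pairs occur only in the initial system.

\section{Randomization}\label{sec:random}

\subsection{Tail bounds}
We use Freedman's inequality for matrix martingales \cite{Tr}, combined with a union bound over dyadic values of the variance, in the following form.

\begin{lemma}\label{lem:freedman}
Let $M_t$ be a matrix martingale with $M_0=0$, whose dimensions and number of steps are at most $\e^{C\cL}$ and whose increments $\Delta_s$ have norm at most $b$. Outside an event of negligible probability, for all $t$,
\[
\|M_t\|^2\lessapprox b^2+\Big\|\sum_{s\leq t}\E_{s-1}\Delta_s\Delta_s^*\Big\|+\Big\|\sum_{s\leq t}\E_{s-1}\Delta_s^*\Delta_s\Big\| .
\]
\end{lemma}

\subsection{Thinning}
The sites to be revealed are selected by a rule of Mat\'ern type. \emph{Generation} $j\geq1$ acts on a $2^{j-1}$-separated subset of $\Z^d$. Each of its points is marked independently with probability $1/2$. A point survives if it is marked and there is no other marked point at distance less than $2^j$. The origin is an exception: if present, it is always marked and always survives. The survivors are $2^j$-separated. When we thin an active set $X$, we allow it to be part of a larger set to which this rule is applied.

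\begin{lemma}\label{lem:thin}
There is $\theta=\theta(d)>0$ such that, for any weights $0\leq w_y\leq w$ on a finite set, fixed before a generation,
\[
\sum_{y\ \mathrm{survives}}w_y\geq\theta\sum_yw_y-\cL^2w
\]
outside an event of negligible probability.
\end{lemma}

\begin{proof}
All but $O(1)$ points survive with probability at least $2^{-5^d}$. The survival events split into $O(1)$ independent families. Apply Chernoff's bound to each family.
\end{proof}

\subsection{An a priori bound}

\begin{lemma}\label{lem:wegner}
W.h.p., the bound $\|G\|\leq\e^{5\cL}$ holds simultaneously for all $W$ such that every site of $\Lambda$ is either a probe or has $W_x=V_x$.
\end{lemma}

\begin{proof}
Let $H_\Lambda=\one_\Lambda H\one_\Lambda$. Wegner's estimate \cite{We} bounds the probability of $\dist(E,\sigma(H_\Lambda))\leq s$ by $C|\Lambda|s/v_*$. In our applications $|\Lambda|/v_*\leq\e^{\cL}$, so we may take $s=\e^{-2\cL}$. For $\psi=Gu$, \eqref{ward} gives $\|\gamma^{1/2}\psi\|^2\leq\|u\|\|\psi\|$. Since $|V-W|\lesssim\gamma^{1/2}$,
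\[
s\|\psi\|\leq\|(H_\Lambda-z)\psi\|\leq\|u\|+C(\|u\|\|\psi\|)^{1/2}.
\]
Thus $\|G\|\lesssim s^{-2}$.
\end{proof}

\section{Decay and Sobolev bounds}\label{sec:decay}

\subsection{Range}
The first lemma is a Combes--Thomas argument on the active set.

\begin{lemma}\label{lem:CT}
Let a system have range $\xi$ on $\Lambda'$, and suppose that $|G_{xy}|\lesssim1$ on $X\times X$. Let $w=W'-W$ be supported in $X$, with $|w|\leq1$. If $\|vG'v\|_{\ell^2(X)\to\ell^2(X)}\leq N$ with $N\geq1$, then $G'$ has range $(N\xi)^C$ on $\Lambda'$.
\end{lemma}

\begin{proof}
Restrict all matrices to $X$. Then $(1+wG)^{-1}=1-wG'$ has norm at most $2N\xi^2$. Conjugation by $\exp(|\cdot-b|/\xi')$ changes $G$ by $O(\xi^C/\xi')$ in norm. So, for $\xi'=(N\xi)^C$, the matrix $T=(1+wG)^{-1}w$ satisfies $|T_{ab}|\leq\xi'\e^{-|a-b|/\xi'}$. Insert this in the identity $G'=G-GTG$ on $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:shells}
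Let $\Lambda=B(x_0,3L)$, $\rho\leq2L$, $r\geq\cL^2+1/v_*$ and $\|G\|\leq\e^{5\cL}$. Let $Z$ have at most $r$ points. Suppose that $G_{uy}$ is negligible whenever $u\in B(x_0,\rho+L/2)$ and $\dist(u,Z\cup\{y\})\geq r$. Then $G$ has range $Cr$ on $B(x_0,\rho)$.
\end{lemma}

\begin{proof}
Let $x\in B(x_0,\rho)$. For integers $t\leq|x-y|/13$ consider the shells $\{t\leq|u-x|\leq t+1\}$. All but $Cr^2$ of them have distance at least $r$ from $Z\cup\{y\}$. Among these choose radii $t_1<\dots<t_k$ with gaps larger than $r+1$ and $k\geq c|x-y|/r-Cr$. Let $M_i$ be the maximum of $|G_{uy}|$ on the $i$th shell. For $B=B(x,t_i)$ and $u\in B$, the identity $[G,\one_B]=-G[H_0,\one_B]G$ gives
\[
|G_{uy}|\leq\sum|G_{uw}||G_{w'y}|,
\]
where $(w,w')$ runs over the oriented edges crossing the boundary of $B$. It follows that $M_{i-1}\leq M_i/\e$ and $|G_{xy}|\leq\e^{C\cL}M_1\leq\e^{C\cL-k}$.
\end{proof}

\subsection{Sobolev inequalities}
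We recall Maz'ya's truncation argument.

\begin{lemma}\label{lem:mazya}
Let $q\geq2$. If $|\{f=1\}|^{2/q}\leq SD(f)$ whenever $0\leq f\leq1$, then $\Sob_q(CS)$ holds.
\end{lemma}

\begin{proof}
Put $f_k=\min((|f|-2^k)_+,2^k)$. Then $\sum_kD(f_k)\leq D(f)$ by \eqref{dirichlet}, and $\|f\|_q^2\lesssim\sum_k4^k|\{|f|\geq2^{k+1}\}|^{2/q}\leq S\sum_kD(f_k)$.
\end{proof}

\begin{lemma}\label{lem:green}
Assume $\Sob_{12}(S)$.
\begin{enumerate}[\rm(a)]
\item A strictly $\delta$-spread system satisfies $\Res(0,CS\delta^{1/3})$.
\item If the range is $\xi$, then $|D^{-1}_{xy}|\lesssim S(\xi^2/|x-y|)^{1/12}$ for $x\neq y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $p_x(y)=-D_{xy}/D_{xx}$ for $y\neq x$, and $p_x(x)=0$. Then
\[
D^{-1}_{xy}=\delta_{xy}/D_{xx}+p_x(y)/D_{yy}+D^{-1}(p_x,p_y).
\]
The second term is $O(\delta^2)$. Since $\|p_x\|_1\leq1$ and $\|p_x\|_\infty\lesssim\delta^2$, the third is at most $S\|p_x\|_{12/11}\|p_y\|_{12/11}\lesssim S\delta^{1/3}$.

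(b) We have $D\geq\e^{-2\cL}$. Deleting the entries with $|x-y|\geq2\xi^2$ therefore changes $D^{-1}$ negligibly. After this deletion let $h=D^{-1}\delta_x\geq0$. Then $\|h\|_{12}^2\leq2Sh(x)$, so $\|h\|_{12}\leq2S$. By the maximum principle, if $h(y)>0$ then the set $\{h\geq h(y)\}$ contains a chain from $y$ to $x$ with steps shorter than $2\xi^2$. It thus has at least $|x-y|/(2\xi^2)$ points.
\end{proof}

\subsection{Connectivity}
Sobolev inequalities on small cubes do not imply one on a large cube, because the network could be cut by widely spaced walls. Connectivity excludes this. Tile $\Z^d$ by cubes $T$ of side $R$. For $X'\subset X$ and $f\geq0$ put $\Phi(T)=\max_{X'\cap T}f$, with $\Phi(T)=0$ if the intersection is empty. Let $\|\nabla\Phi\|^2$ be the sum of the squared differences over adjacent tiles.

\begin{lemma}\label{lem:coarse}
Let a system be $\ell$-connected, possibly with the threshold $\ell^{-3d}$ halved.
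\begin{enumerate}[\rm(a)]
\item It satisfies $\Sob_6(\ell^C)$.
\item Thin $X$ by $j\leq\cL$ generations, and let $R\geq(2^j\ell r\cL)^C$. W.h.p., for every set $X'$ obtained by deleting at most $r$ of the survivors, $\|\nabla\Phi\|^2\leq R^CD(f)$ for all $f\geq0$ on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{dirichlet}, $D(f)$ is the sum of the terms $|D_{xy}|(f_x-f_y)^2$ over all edges and of the terms $(\sum_yD_{xy})f_x^2$ over all sites. Let $\mathcal E$ be the part of this sum in a cube of side $\rho\geq\ell$. Along a path of links in that cube, $f$ changes by at most $\rho^C\mathcal E^{1/2}$. The same quantity bounds $|f|$ at a sink in the cube.

(a) Take $X'=X$ and $R=2\ell+1$. From every active site we can reach either a sink or any prescribed adjacent tile. So $\|\nabla\Phi\|^2\leq\ell^CD(f)$. Now use $\|\Phi\|_6\lesssim\|\nabla\Phi\|$, which holds on $\Z^d$ for $d\geq3$.

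(b) Let $x\in X$, and let $T$ be adjacent to the tile of $x$. Follow chains of cubes of side $2\ell+1$. Within distance $CR$, the site $x$ is then joined either to a sink or to at least $c(R/\ell)^d$ sites of $T$. In the second case, $j$ applications of Lemma~\ref{lem:thin} show that more than $r$ of these sites survive, so one of them lies in $X'$. A union bound over $x$ and $T$ gives the claim.
\end{proof}

The next lemma is a converse, and it produces a local conclusion.

\begin{lemma}\label{lem:connect}
Let a system have range $\xi$ and satisfy $\Sob_6(\xi)$. Suppose that, with $X'=X$ and some $R\leq\xi^C$,
\[
\|\nabla\Phi\|^2\leq\xi^C(D(f)+1)\qquad\text{for }0\leq f\leq1 .
\]
Then the system is $\xi^{C_2}$-connected, where $C_2$ depends only on $C$ and $d$.
\end{lemma}

\begin{proof}
Let $\ell=\xi^{C_2}$, and suppose that $\Omega_x$ contains no sink. Put $f(y)=\e^{-|y-x|_1/\ell}\one_{\Omega_x}(y)$. Edges longer than $2\xi^2$, and edges that leave $B(x,\ell^2)$, contribute negligibly to $D(f)$. All other edges that leave $\Omega_x$ have weight below $\ell^{-3d}$. Hence $D(f)\lesssim\xi^4\ell^{-2}\|f\|_2^2$. Also $1\leq\xi D(f)$, since $f(x)=1$. Thus $\|\nabla\Phi\|^2\leq\xi^C\ell^{-2}\|f\|_2^2$.

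Index the tiles by $k\in\Z^d$, with $x$ in tile $0$. Let $\pi$ be the product probability measure proportional to $\e^{-2R|k|_1/\ell}$, and let $O$ be the set of tiles that meet $\Omega_x$. We have shown that $\pi(\partial O)\leq\xi^C\ell^{-2}\pi(O)$. On the other hand,
\[
\pi(O)\pi(O^c)\lesssim\ell\,\pi(\partial O).
\]
In one dimension this follows by summing a geometric series, and it tensorizes by the Efron--Stein inequality. So $\pi(O^c)\leq\xi^C/\ell$. For $|y-x|\leq10\ell$, the tiles inside $B(y,\ell)$ have measure at least $c$. One of them therefore belongs to $O$.
\end{proof}

\section{Local bounds}\label{sec:local}

\subsection{Revealing the discarded sites}

\begin{proposition}\label{prop:flow}
Consider a tuned system with $|g-m|\leq\eps_0$ on $X$, $\re\Psi\geq1/4$ and range $\xi$ on $\Lambda'$. Suppose that it is $\delta$-spread and satisfies $\Res(\sigma,\kappa)$, where $\delta$ and $\sigma$ are small and $\kappa\leq\delta^2$. Thin $X$ to $X'$ by $j\leq\cL$ generations. In the last one, up to $\cL^2$ further sites may be discarded. W.h.p., after revealing $X\setminus X'$ the system can be tuned so that the following hold.
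\begin{enumerate}[\rm(a)]
\item $|G'_{xy}-G_{xy}|\lessapprox\delta$ for $x,y\in X'$, and the lower bound for $\re\Psi$ drops by at most $\delta^{1/2}$.
\item $D'\geq(1-\delta^{1/2})\Sc_{X'}D$, and $\Res(\sigma+C\delta^{1/2},2\kappa)$ holds.
\item After $i$ generations, the range on $\Lambda'$ is $\xi^{(i)}=C^i\xi^C$.
\item Suppose that for some $i<j$ the survivors of $i$ generations are $2\xi^2$-separated, and that $X'$ is $2(\xi^{(i)})^2$-separated. Then
\[
|G'_{xy}|^2\lessapprox(\sigma+\delta^{1/2})\delta^2+\kappa\qquad\text{for distinct }x,y\in X'.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
A superscript $0$ marks the initial objects, and unmarked objects are the current ones. Within a generation, let $Y$ be the set of discarded sites that are still active. A \emph{step} reveals a uniformly chosen $a\in Y$, and we assign it the duration $1/|Y|$. A time integral means the corresponding sum over steps. We group the steps of each generation into blocks. A block either has total duration at most a small constant $c_0$ or consists of a single step. After each block we tune the system by Lemma~\ref{lem:tune}. The total duration and the number of blocks are $\lessapprox1$.

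Put $\delta_1=\delta^{9/10}$ and
\[
Q=\max_{x\in X}\sum_{y\in X\setminus\{x\}}\gamma_y|G_{xy}|^4 .
\]
Initially $Q\lesssim\delta^2$. Define the \emph{error} of a step to be the new $D$ minus $\Sc_{X\setminus\{a\}}D$. The error of a tuning is the change of $D$. Let $\widetilde D$ be $D^0$ plus all errors so far, extended by zero to $X^0$, and define $\widetilde\Psi$ in the same way. By induction,
\begin{equation}\label{lift}
D=\Sc_X\widetilde D,\qquad\Psi=\Sc_X\widetilde\Psi .
\end{equation}
We stop after the first step or tuning at which one of the following conditions, or condition \eqref{stop4} below, fails:
\begin{gather}
\mu\leq\delta_1,\qquad|G_{xy}-G^0_{xy}|\leq\delta_1\quad(x,y\in X),\label{stop1}\\
|\widetilde D(f)-D^0(f)|\leq\delta^{1/2}D^0(f),\qquad\|\widetilde\Psi-\Psi^0\|\leq\delta^{1/2},\label{stop2}\\
Q\leq\delta^{19/10}.\label{stop3}
\end{gather}
The estimates below use these conditions only at earlier times. They show that w.h.p.\ the conditions still hold at the stopping time, so that the process runs to the end.

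\smallskip\noindent\emph{Step 1: Entries.}
Let $s$ be a time at which the system is tuned. For $t>s$, let $\bar Q$ be the maximum of $Q$ on $[s,t)$. For $x,y$ active at time $t$, write
\begin{equation}\label{decomp}
G_{xy}(t)=G_{xy}(s)+M_{xy}+R_{xy}.
\end{equation}
Here $M_{xy}$ is the martingale part of the sum of the increments $-t_aG_{xa}G_{ay}$. An increment is set to zero if $a\in\{x,y\}$, or if $x$ or $y$ has already been revealed. The term $R_{xy}$ contains the conditional means and the tunings. The increments are $O(\delta_1^2)$, since $v_a\leq\delta^2$ whenever $a$ belongs to a close pair. Lemma~\ref{lem:freedman} gives
\begin{equation}\label{Mxy}
|M_{xy}|^2\lessapprox\delta^3+\int_s^t\sum_{a\in Y\setminus\{x,y\}}\gamma_a|G_{xa}|^2|G_{ay}|^2\lessapprox\delta^3+\bar Q=:q .
\end{equation}
By \eqref{moments} and \eqref{ward}, the conditional mean of an increment is $O(\mu/|Y|)$. Since $\|A\|\leq1$, the same bound holds for its $\ell^2(\gamma)$ norm in $y$. Each block starts with $\mu=0$, so within a block $\max\mu\leq\cL^Cq^{1/2}+Cc_0\max\mu$. Together with Lemmas~\ref{lem:change} and~\ref{lem:tune}, this gives
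\begin{equation}\label{Rxy}
\mu^2+|R_{xy}|^2+\sum_{y\in X}\gamma_y|R_{xy}|^2\lessapprox q .
\end{equation}
As $q\lesssim\delta^{19/10}$, condition \eqref{stop1} persists.

\smallskip\noindent\emph{Step 2: The matrices $D$ and $\Psi$.}
Consider the step that reveals $a$. Let $u=JG_a$, restricted to the remaining channels. By \eqref{reveal}, the difference $\Delta$ between the new $\widehat D$ and the Schur complement of the old one is given by
\begin{align*}
\Delta(f,h)={}&-\im\Big(t_a\sum_cu_c^2f_ch_c\Big)+2\re\Big(t_a\sum_{c,c'}\overline{A_{cc'}}u_cu_{c'}f_ch_{c'}\Big)\\
&-\big(|t_a|^2-\gamma_a^2/D_{aa}\big)\sum_c|u_c|^2f_c\sum_c|u_c|^2h_c .
\end{align*}
Its restriction to the active sites is the error of the step. Both matrices have zero row sums, so constants may be subtracted from $f$ and from $h$. Let $f$ be a function on $X^0$. We restrict it to $X$ and extend it by zero to the other channels. By \eqref{dirichlet}, \eqref{lift} and \eqref{stop2},
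\begin{equation}\label{stars}
\sum_{a\in X}\gamma_a\|u(f-f_a)\|^2\leq2D(f)\leq4D^0(f).
\end{equation}
By \eqref{pivots} and \eqref{moments}, the mean of $\Delta(f)$ over $V_a$ is $O(\mu\gamma_a\|u(f-f_a)\|^2)$. Averaging over $a$ gives $O(\mu D^0(f)/|Y|)$.

We turn to the variance. If $0\leq p_x\leq b\gamma_x$ and $\sum p_x\lesssim1$, then the resistance bound gives $\|p^{1/2}(D^0)^{-1}p^{1/2}\|\lesssim b+\kappa$, that is,
\begin{equation}\label{localres}
\sum_xp_xh_x^2\lesssim(b+\kappa)D^0(h).
\end{equation}
Let $\cN_a$ be the set of active sites close to $a$. Then \eqref{localres} gives
\[
\|uh\one_{\cN_a^c}\|^2\lesssim\delta_1^2D^0(h),\qquad\|uh\one_{\cN_a}\|^2\lesssim D^0(h).
\]
Moreover $\|A\one_{\cN_a}\|\lesssim\delta^2$ by \eqref{ward}, and $v_a\leq\delta^2$ if $\cN_a\neq\emptyset$. Splitting $h$ accordingly, we obtain
\[
|\Delta(f,h)|\lesssim v_a\big(\delta_1\|u(f-f_a)\|+\|u(f-f_a)\one_{\cN_a}\|\big)D^0(h)^{1/2}.
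\]
By \eqref{stars} and Definition~\ref{def:conditions}(a), the matrix $\Delta^\sharp=(D^0)^{-1/2}\Delta(D^0)^{-1/2}$ therefore has conditional second moment $O(\delta_1^2/|Y|)$. The bound $|\Delta(f,h)|\lesssim v_a\|uf\|\|uh\|$ gives $\|\Delta^\sharp\|\lesssim\delta_1^2$. Lemmas~\ref{lem:freedman} and~\ref{lem:change} now yield $|\widetilde D(f)-D^0(f)|\lessapprox\delta_1D^0(f)$.

For $\Psi$, the error of the step is the bilinear form
\[
2t_a\sum_{x,y}f_xG_{xa}(v_xG_{xy}v_y)G_{ay}h_y-\big(t_a^2-v_a^2/\Psi_{aa}\big)\sum_xv_xG_{xa}^2f_x\sum_yv_yG_{ya}^2h_y .
\]
Let $G_af$ denote the pointwise product on $X\setminus\{a\}$. The same splitting of $h$ bounds this form by $Cv_a\delta_1\|G_af\|\|h\|$. Its mean over $V_a$ is $O(\mu v_a^2\|G_af\|\|G_ah\|)$. Since $\sum_av_a^2\|G_af\|^2\lesssim\|f\|^2$, we obtain $\|\widetilde\Psi-\Psi^0\|\lessapprox\delta_1$. So \eqref{stop2} persists.

\smallskip\noindent\emph{Step 3: Rows.}
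By \eqref{stop1}, $D_{xx}=(1+O(\delta_1))D^0_{xx}$. With \eqref{lift} and \eqref{stop2}, it follows that the current system satisfies $\Res(\sigma',2\kappa)$, where $\sigma'=\sigma+C\delta^{1/2}$. For $\phi\geq0$, apply $D(\phi)\geq2\langle\nu,\phi\rangle-D^{-1}(\nu)$ with $\nu_x=D_{xx}\phi_x$. This gives
\begin{equation}\label{smoothing}
\sum_{a\neq y}\gamma_a\gamma_y|G_{ay}|^2\phi_a\phi_y\lesssim\sigma'\sum_y\gamma_y\phi_y^2+\kappa\Big(\sum_y\gamma_y\phi_y\Big)^2 .
\end{equation}
Multiply the first inequality in \eqref{Mxy} by $\gamma_y|M_{xy}|^2$, and sum over the sites $y\neq x$ that are active at time $t$. At each time $t'$ in the integral, use \eqref{smoothing} with
\[
\phi_y=|M_{xy}|^2\one_{X(t)}(y)+|G_{xy}(t')|^2\quad(y\neq x),\qquad\phi_x=0 .
\]
Here $\sum\gamma_y\phi_y\lesssim1$ by \eqref{decomp}, \eqref{Rxy} and \eqref{ward}. Since $\sigma'$ is small, we get $\sum_y\gamma_y|M_{xy}|^4\lessapprox\sigma'\bar Q+\kappa+\delta^3$. By \eqref{Rxy}, $\sum_y\gamma_y|R_{xy}|^4\lessapprox q^2\leq\delta^3$. Hence
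\begin{equation}\label{Qbound}
Q(t)\lessapprox\max_{x\in X(t)}\sum_{y\in X(t)\setminus\{x\}}\gamma_y|G_{xy}(s)|^4+\sigma'\bar Q+\kappa+\delta^3 .
\end{equation}
Taking $s=0$ and absorbing $\sigma'\bar Q$, we find $Q\lessapprox\delta^2$ at all times. So \eqref{stop3} persists.

\smallskip\noindent\emph{Step 4: Range.}
We now control the resolvent on all of $X^0$, including the revealed sites. Put
\[
n(x)=\sum_{y\in X^0}v_y^2|G_{xy}|^2\quad(x\in X),\qquad N=\|vGv\|_{\ell^2(X^0)\to\ell^2(X^0)} .
\]
Initially both are $O(1)$. Suppose that $n\leq n_i$ at the start of the $i$th generation. At that time, let $\gamma^+(y)$ be the total weight of the channels at $y$ that are not discarded in this generation. By Lemma~\ref{lem:thin}, w.h.p.\ $\sum_y\gamma^+(y)|G_{xy}|^2\geq c_1$ for all $x\in X$. For the duration of the generation we fix the signed weight
\[
\varpi=2c_1^{-1}n_i\gamma^+-v^2\one_{X^0},\qquad\text{and put}\quad F(x)=\langle G_x,\varpi G_x\rangle .
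\]
At the start of the generation, $F\geq n_i$. The last stopping condition is
\begin{equation}\label{stop4}
F\geq0\text{ on }X,\qquad N\leq\delta^{-1/10}n_i .
\end{equation}
By \eqref{ward}, it implies $n\leq Cn_i=:n_{i+1}$.

A step changes $F(x)$ by
\[
-2\re\big(t_aG_{xa}\langle G_x,\varpi G_a\rangle\big)+|t_aG_{xa}|^2F(a).
\]
The second term is nonnegative. By \eqref{ward}, $\|\one_{X^0}vGJ^*\|^2\leq N$, and therefore
\[
|\langle G_x,\varpi G_a\rangle|\lesssim n_i,\qquad\sum_{a\in X}\gamma_a|\langle G_x,\varpi G_a\rangle|^2\lesssim\delta^{-1/10}n_i^2 .
\]
Put $b=\delta_1\delta^{-1/20}n_i$. The first term has size $O(b)$, conditional mean $O(b/|Y|)$ and conditional variance $O(b^2/|Y|)$. By Lemma~\ref{lem:change}, a tuning changes $F(x)$ by $\lessapprox b$. So $F\geq n_i/2$ throughout the generation.

A step changes $vGv$ by $-t_a(vG_a)(vG_a)^T$. This has norm $O(n_i)$, conditional mean $O(\mu N/|Y|)$ and conditional second moments $O(n_iN/|Y|)$. A tuning changes $vGv$ by $\lessapprox\delta_1N$. By Lemma~\ref{lem:freedman}, the running maximum $\bar N$ satisfies $\bar N\lessapprox n_i+(n_i\bar N)^{1/2}+\delta_1\bar N$. Hence $N\lessapprox n_i$, and \eqref{stop4} persists.

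\smallskip\noindent\emph{Conclusion.}
W.h.p.\ the process is never stopped. Parts (a) and (b) follow from Steps 1--3 and \eqref{lift}. Part (c) follows from $N\lessapprox C^i$ and Lemma~\ref{lem:CT}. For (d), let $t_1$ be the end of the $i$th generation. For $s=0$ and $t\geq t_1$, the first term in \eqref{Qbound} is negligible. Thus $Q\lessapprox\sigma'\delta^2+\kappa$ from time $t_1$ on. Now use \eqref{decomp}--\eqref{Rxy} with $s=t_1$. By (c), $G_{xy}(t_1)$ is negligible for distinct $x,y\in X'$.
\end{proof}

\subsection{Iteration}
We group the generations into \emph{stages}. Stage $i$ ends with generation $a_1^i$, where $a_1$ is a large integer. Put $\rho_i=C_1^{a_1^i}$, where $C_1\geq2$ is the square of the constant in Proposition~\ref{prop:flow}(c). Let $C_*$ be a constant, fixed in Section~\ref{sec:global} independently of $a_1$.

We say that a system is \emph{at stage $i$} if it has been thinned at most up to the end of that stage and has range $\rho_i^{C_*}$. If $a_1$ is large, then Proposition~\ref{prop:flow} takes such a system to one of range $\rho_k$ at the end of any later stage $k$. Moreover, the survivors of stage $k+1$ are $\rho_k^{10C_*}$-separated. In particular, part (d) applies to any run of two or more stages.

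In the next statement the conditions $|g-m|\leq\eps_0$ and $\re\Psi\geq1/4$ are assumed with enough room for the stated losses.

\begin{corollary}\label{cor:cycle}
For each $M\geq2$ there is $k$ with the following property. Let a tuned system at stage $i$ be $\delta$-spread and satisfy $\Res(\delta,\delta^2)$ and $\Sob_{12}(\rho_i)$, where $\delta\geq1/\rho_i$ is small. Thin it up to the end of stage $i+k$ or of any later stage, using at most $\cL$ generations. W.h.p.\ we obtain a tuned, strictly $\delta^M$-spread system with $D'\geq\frac12\Sc_{X'}D$. The parameters $g_x$ and the lower bound for $\re\Psi$ change by at most $\delta^{1/3}$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:green}(b), after $O_M(1)$ stages we have $|D^{-1}_{xy}|\leq\delta^{3M}$ for distinct survivors. Also $D^{-1}_{xx}\leq(1+2\delta)/D_{xx}$. Apply Proposition~\ref{prop:flow} over these stages. By (a) and (b), the new system is strictly $\delta^{9/10}$-spread and satisfies $\Res(C\delta^{1/2},C\delta^{3M})$.

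Now apply the proposition $O_M(1)$ more times, each time over at least two stages. Throughout, $\sigma\lesssim_M\delta^{9/20}$ and $\kappa\lesssim_M\delta^{3M}$. By (d), each application multiplies the spreading parameter by $\delta^{1/5}$, until it reaches $\delta^M$.
\end{proof}

Suppose that a system at stage $i$ is strictly $\delta$-spread, with $\delta\geq1/\rho_i$, and satisfies $\Sob_{12}(\delta^{-1/12})$. By Lemma~\ref{lem:green}(a), the corollary applies with $\delta^{1/9}$ in place of $\delta$ and with $M=18$. We call this a \emph{cycle}. It takes a bounded number of stages, replaces $\delta$ by $\delta^2$, and at most doubles the Sobolev constants. It can therefore be repeated.

\section{Removal of defects}\label{sec:defects}

The next lemma allows us to reveal a set $\cD$ of inactive probes about which nothing is known. Waves emitted from $\cD$ might concentrate on a few active sites. We reveal those sites too, and a determinant shows that this process stops.

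\begin{lemma}\label{lem:heal}
Let a tuned system be strictly $\delta$-spread, with $\delta$ small, range $\xi\geq1/\delta$ and $\|G\|\leq\e^{5\cL}$. Assume $\Sob_6(S)$. Let $\cD$ be a set of inactive probes, and suppose that
\[
S+\cL^2|\cD|v_*^{-2}\leq\delta^{-1/10}.
\]
Then there is a set $Z\subset X$, determined by the system, with $|Z|\leq\delta^{-1/3}$ and within distance $\xi^3$ of $\cD$, that has the following property. Replace $W$ by $V$ on $\cD\cup Z$, and suppose that $\|G'\|\leq\e^{5\cL}$. Then the system with active set $X\setminus Z$ satisfies:
\begin{enumerate}[\rm(a)]
\item on $X\setminus Z$, the entries of $G'-G$ and the norm of $\Psi'-\Psi$ are $O(\delta^{1/10})$;
\item $D(f)\leq2D'(f)+C\delta^{-1/3}$ for $0\leq f\leq1$ supported in $X\setminus Z$;
\item $\Sob_6(CS+Cv_*^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b=\delta^{1/10}$ and $s=\e^{-6\cL}$. For $Z\subset X$, let $J_Z$ be $J$ without the probe channels of $\cD\cup Z$. Define a positive form on $\C^{\cD\cup Z}$ by
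\[
q_Z(u)=\|J_ZGu\|^2+s^2\|u\|^2 .
\]
Start with $Z=\emptyset$. As long as some $y\in X\setminus Z$ violates
\begin{equation}\label{leverage}
|(Gu)(y)|^2\leq b^2q_Z(u)\qquad\text{for all }u\in\C^{\cD\cup Z},
\end{equation}
add one such $y$ to $Z$. It lies within $2\xi^2$ of $\cD\cup Z$. On the old coordinates, this subtracts $\gamma_y|(Gu)(y)|^2$ from the form, which multiplies the determinant by at most $1-\gamma_yb^2$. The new diagonal entry is at most
\[
d_y=\im G_{yy}-\gamma_y|G_{yy}|^2+s^2\asymp1 .
\]
Let $\hat q_Z$ be $q_Z$ with each coordinate $y\in Z$ rescaled by $d_y^{-1/2}$. By the Hadamard--Fischer inequality,
\[
\det\hat q_Z\leq\exp\big(C\cL|\cD|-cv_*^2b^2|Z|\big).
\]

For a lower bound, let $u\in\C^Z$ be such that $Gu=0$ on $\cD$. By \eqref{ward},
\[
q_Z(u)=\langle u,\im G\,u\rangle-\sum_{y\in Z}\gamma_y|(Gu)(y)|^2+s^2\|u\|^2\geq\sum_{y\in Z}(d_y-C\delta|Z|)|u_y|^2,
\]
provided $\delta|Z|\leq1$. So all but $2|\cD|$ eigenvalues of $\hat q_Z$ are at least $1-C\delta|Z|$. The others are at least $cs^2$. As long as $\delta|Z|^2\leq1$, it follows that $\det\hat q_Z\geq c\,\e^{-C\cL|\cD|}$. Comparing the two bounds gives $|Z|\lesssim\delta^{-3/10}$. (If $\cD$ is empty, then so is $Z$.) The process therefore stops before $|Z|$ reaches $\delta^{-1/3}$, and then \eqref{leverage} holds on $X\setminus Z$.

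(a) For any vector $w$ we have $(G'-G)w=Gu$, where $u=(W-W')G'w$ is supported in $\cD\cup Z$ and $s\|u\|\leq\|w\|$. First take $w=J_Z^*h$ with $\|h\|=1$. Both $J_ZGJ_Z^*$ and $J_ZG'J_Z^*$ are contractions, so $q_Z(u)\lesssim1$. By \eqref{leverage} and the symmetry of $G$ and $G'$,
\begin{equation}\label{rowchange}
\|J_Z(G'_x-G_x)\|\lesssim b,\qquad x\in X\setminus Z .
\end{equation}
Next take $w=\delta_x$. Then \eqref{leverage} and \eqref{rowchange} give the bound on the entries. The bound on $\Psi$ follows from \eqref{rowchange} by Schur's test.

(b) Extend $A'$ by zero. Then $A-A'$ has norm at most $2$ and rank at most $3|\cD\cup Z|$. Now use \eqref{dirichlet}.

(c) Let $0\leq f\leq1$ and $k=|\{f\geq1/2\}|$, and let $c'$ be a small constant. If $k\geq c'\delta^{-2}$, then $D(f)\geq k^{1/3}/(4S)$, which is much larger than $\delta^{-1/3}$. So $D'(f)\gtrsim k^{1/3}/S$ by (b). If $k<c'\delta^{-2}$, then for $x\in X\setminus Z$ the bound \eqref{rowchange} gives
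\[
\sum_{y:f_y\geq1/2}\gamma_y|G'_{xy}|^2\lesssim\lambda_0^2+c'+b^2 .
\]
This is less than half of $\|J_ZG'_x\|^2=\im G'_{xx}$. By \eqref{dirichlet}, $D'(f)\gtrsim v_*^2|\{f=1\}|$. Lemma~\ref{lem:mazya} finishes the proof.
\end{proof}

\section{Local to global arguments}\label{sec:global}

\subsection{Good points}
Let $i_n=a_2^ni_0$ with large integers $a_2,i_0$, and put
\[
\xi_n=\rho_{i_n},\quad\ell_n=\xi_n^{C_2},\quad L_n=\xi_n^{C_3},\quad\delta_n=\xi_{n-1}^{-C_4},\quad r_n=2^{a_1^{i_n}},\quad p_n=L_{n+1}^{-2d}.
\]
The constants are chosen large in the order $C_2,C_3,C_4,C_*,a_1,a_2,i_0$, and then $\lambda_0=1/(2\xi_0)$. Note that $\log\xi_{n+1}\asymp(\log\xi_n)^{a_2}$. When constructing level $n+1$ we take
\[
\cL=(\log L_{n+3})^2 .
\]
This is bounded by a fixed power of $\log\xi_{n-2}$. Hence any fixed negative power of $\xi_{n-2}$ is small, and $\exp(-\xi_{n-2}^c)$ is negligible, once $i_0$ is large.

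We define random sets $X_0\supset X_1\supset\cdots$ together with good and bad points. The set $X_0$ is $\Z^d$ thinned up to the end of stage $i_0$.

\begin{definition}\label{def:good}
Let $n\geq2$. A point $x$ is \emph{$n$-good} if there is a tuned system on $B(x,3L_n)$, called a \emph{witness}, with the following properties.
\begin{enumerate}[(i)]
\item The active set is $X_n\cap B(x,L_n)$. On the rest of $B(x,L_n)$ we have $W=V$, and $|W|\leq1$ everywhere.
\item $|g-m|\leq(1-2^{-n})\eps_0$ on the active set, and $\re\Psi\geq1/4+2^{-n-3}$.
\item The system is strictly $\delta_n$-spread, satisfies $\Sob_6(\delta_n^{-1/20})$, is $\ell_n$-connected, and has range $\xi_n$ on $B(x,L_n)$.
\end{enumerate}
The point is \emph{$n$-relevant} if $v_x\geq1/\xi_{n-2}$. It is \emph{$n$-bad} if it is $n$-relevant and not $n$-good. There are no bad points for $n<2$.
\end{definition}

To obtain $X_{n+1}$, thin $X_n$ up to the end of stage $i_{n+1}$, and then discard all sites within distance $r_{n+1}/10$ of an $n$-bad point. The set $X_n$ is $r_n$-separated.

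The conditions on a witness are closed and $W$ ranges over a compact set. So goodness is measurable and witnesses can be selected measurably. They depend only on $X_n$ and on $V$ outside $X_n$. By induction, given these data and the earlier marks, the variables $V|_{X_n}$ are independent and have their original laws. Also by induction, $n$-goodness of $x$ depends only on the marks and the potential in $B(x,2L_n)$.

\begin{proposition}\label{prop:main}
For all $n$ and $x$ we have $\PP(x\text{ is $n$-bad})\leq p_n$.
\end{proposition}

\subsection{Gluing}
Fix $x_0$ and let $\Lambda=B(x_0,3L_{n+1})$. In this subsection we assume that all points of $B(x_0,4L_{n+1})$ are $n$-relevant, and that
\begin{equation}\label{fewbad}
\text{the $n$-bad points in $B(x_0,4L_{n+1})$ lie in at most $\cL$ cubes of radius $4L_n$.}
\end{equation}
Put $W=V$ on $\Lambda\setminus X_n$. Make each $y\in X_n\cap\Lambda$ a probe, with $g_y$ taken from the witness at $y$ if $y$ is good, and $g_y=m$ otherwise. Let $\cD$ consist of the sites of $X_n\cap B(x_0,L_{n+1})$ within distance $L_n$ of a bad point. The other sites of $X_n\cap B(x_0,L_{n+1})$ form the active set $X$.

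\begin{lemma}\label{lem:glue}
On the event of Lemma~\ref{lem:wegner}, this system can be tuned by a negligible change. It then has the following properties.
\begin{enumerate}[\rm(a)]
\item It is strictly $2\delta_n$-spread, and $\re\Psi\geq1/4+2^{-n-3}-1/\xi_n$.
\item It has range $\xi_n^{C_*}$ on $B(x_0,2L_{n+1})$.
\item It is $\ell_n$-connected, with the threshold halved.
\item It satisfies $\Sob_6(\ell_n^C)$ and $\Sob_{12}(C\delta_n^{-1/20})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L=L_n$ and $\xi=\xi_n$. Let $G^1$ belong to the witness at $y$, let $|y-y'|\leq L/2$, and put $B=B(y',L/2)$. Let $G^2$ be any other resolvent on a cube that contains a neighborhood of $B$. For $u\in B(y',L/4)$, the geometric resolvent identity gives
\begin{equation}\label{gri}
G^2_{uw}=G^1_{uw}\one_B(w)+\sum_{a\in B}G^1_{ua}(W^1_a-W^2_a)G^2_{aw}+O(\e^{-\sqrt L})\max_a|G^2_{aw}| .
\end{equation}

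We first show that overlapping witnesses nearly agree. Let $G^2$ belong to the witness at $y'\in X_n$. On $B$, the difference $W^1-W^2$ is supported in $X_n$ and is $O(\eps_0v^2)$. Put $f=(W^1-W^2)/v$. Both systems are tuned, so \eqref{gri} with $w=u\in X_n$ reads
\[
\sum_{a\in X_n\cap B}\Theta_{ua}f_a=O(\e^{-c\sqrt L}),\qquad\Theta_{ua}=(1+O(\lambda_0))\delta_{ua}-v_uG^1_{ua}G^2_{ua}v_a .
\]
By \eqref{gri} and $\|A\|\leq1$, we also have $\sum_{a\in X_n\cap B}v_a^2|G^1_{ua}-G^2_{ua}|^2\lesssim\eps_0^2$. Schur's test gives $\Theta=\Psi^1+O(\eps_0)$ on $X_n\cap B(y',L/4)$, so $\re\Theta\geq1/5$ there. Conjugation by $\chi=\exp(-|\cdot-y'|/\sqrt L)$ changes this matrix by $O(\xi^C/\sqrt L)$. After multiplication by $\chi(u)$, the terms with $a\notin B(y',L/4)$ are $O(\e^{-c\sqrt L})$. Hence
\[
|W^1_{y'}-W^2_{y'}|\lesssim\e^{-c\sqrt L}.
\]

Now let $y$ have distance greater than $L$ from the bad points and from the boundary of $\Lambda$. By what we just proved, the glued potential agrees with the witness at $y$ on $B(y,L/2)$, up to $O(\e^{-c\sqrt L})$. Apply \eqref{gri} with $G^2=G$ and $y'=y$. For $u\in B(y,L/4)$, the row $G_u$ differs negligibly from the corresponding row of the witness.

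So the mismatch is negligible, and the bound on the entries carries over. The bound on $\re\Psi$ follows from the IMS formula with a partition of unity at scale $L/10$, whose error is $O(\xi^C/L^2)$. We can now tune, and by Lemma~\ref{lem:wegner} this changes $G$ negligibly. Part (b) follows from Lemma~\ref{lem:shells}, with $Z$ the set of bad points and $r=\cL^2(9L)^d$. For (c), follow the paths of the witness. If a path enters a probe that is not in $X$, then its last site before that probe is a sink.

The first inequality in (d) is Lemma~\ref{lem:coarse}(a). Call its constant $S_1=\ell_n^C$, and put $S=\delta_n^{-1/20}$. Suppose that the support of $f$ has at most $64S_1^6$ points. Split it into the components formed by steps of length at most $2\xi^2$. Each has diameter at most $L/4$, if $C_3$ is large, and they interact negligibly. The witnesses therefore give $\|f\|_6^2\leq2SD(f)$.

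Finally, let $0\leq f\leq1$ be arbitrary, and let $k=|\{f=1\}|\geq1$. Suppose that $D(f)\leq k^{1/6}$. Then $k^{1/3}\leq S_1k^{1/6}$, so $D(f)\leq S_1$ and $|\{f\geq1/2\}|\leq64S_1^6$. The previous bound applies to $(2f-1)_+$ and gives $k^{1/3}\leq8SD(f)$. Thus $k^{1/6}\leq8SD(f)$ in all cases, and Lemma~\ref{lem:mazya} applies.
\end{proof}

\subsection{Induction on scales}

\begin{lemma}\label{lem:step}
Let $n\geq3$. Suppose that every point of $B(x_0,4L_{n+1})$ is $n$-relevant and is $n$-bad with probability at most $p_n$. Then $x_0$ is $(n+1)$-good with probability at least $1-p_{n+2}^2$.
\end{lemma}

\begin{proof}
If \eqref{fewbad} fails, then there are at least $\cL$ bad points at mutual distances greater than $4L_n$. By independence, this has probability at most $((9L_{n+1})^dp_n)^{\cL}\leq\e^{-\cL}$. We therefore assume \eqref{fewbad} and start from the system of Lemma~\ref{lem:glue}, which is at stage $i_n$. We abandon the construction if a resolvent of norm greater than $\e^{5\cL}$ appears. This rule uses only revealed variables, and by Lemma~\ref{lem:wegner} w.h.p.\ it is never invoked.

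Run cycles until the system is strictly $\delta_{n+1}^{20}$-spread. Since $\log(1/\delta_{n+1})\lesssim a_1^{i_n}$, this takes $O(i_n)$ cycles. It ends at a stage $i=O(i_n)$ with $\rho_i\geq\delta_{n+1}^{-20}$, where the implied constants do not depend on $a_2$. The Sobolev constants have grown by a factor $2^{O(i_n)}\lessapprox1$.

By \eqref{fewbad}, $|\cD|\lessapprox L_n^d$. So, if $C_4$ is large, Lemma~\ref{lem:heal} applies with $\delta=\delta_{n+1}^{20}$. Reveal $\cD\cup Z$. By the resolvent identity, $G'_{uy}$ is negligible if $u\in B(x_0,2L_{n+1})$ has distance at least $2\rho_i^2$ from $\cD\cup Z\cup\{y\}$. Lemma~\ref{lem:shells} gives range $C\rho_i^2$ on $B(x_0,L_{n+1})$. Now tune. By Lemmas~\ref{lem:change} and~\ref{lem:CT}, the system is again at stage $i$. It is strictly $\delta_{n+1}$-spread and satisfies $\Sob_6(\cL^C\ell_n^C)$.

Run one more cycle, up to the end of stage $i_{n+1}$. There is room for it if $a_2$ is large. In its last generation, also discard the survivors within $r_{n+1}/10$ of a bad point. There is at most one of these for each cube in \eqref{fewbad}. The set $\cD\cup Z$ lies within $L_n+\rho_i^3\leq r_{n+1}/10$ of the bad points. So the final active set is exactly $X'=X_{n+1}\cap B(x_0,L_{n+1})$.

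The total change in $g$ and in the lower bound for $\re\Psi$ is $\lessapprox\delta_n^{1/30}$, which is less than $2^{-n-5}\eps_0$. The final system is strictly $\delta_{n+1}$-spread, has range $\xi_{n+1}$, and satisfies $\Sob_6(\delta_{n+1}^{-1/20})$. It remains to check connectivity.

Let $D$ and $D'$ belong to the glued system and the final system. Combine the Schur complement bounds of all the cycles with Lemmas~\ref{lem:heal}(b) and~\ref{lem:change}. This shows that every $f:X'\to[0,1]$ has an extension $\tilde f:X\to[0,1]$ with
\[
D(\tilde f)\leq\xi_{n+1}(D'(f)+1).
\]
Apply Lemma~\ref{lem:coarse}(b) to the glued system, with $r=\xi_{n+1}$ and $R=\xi_{n+1}^C$. W.h.p.\ we get $\|\nabla\Phi\|^2\leq\xi_{n+1}^C(D'(f)+1)$, with $C$ independent of $C_2$ and of the later constants. By Lemma~\ref{lem:connect}, the final system is $\ell_{n+1}$-connected, and so it is a witness. The total failure probability is $\lessapprox\e^{-\cL}$, which is less than $p_{n+2}^2$.
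\end{proof}

A region where $v$ is very small enters the induction at a late level. The next lemma starts it there.

\begin{lemma}\label{lem:direct}
Let $n\geq2$ and $1/\xi_{n-1}\leq v_{x_0}\leq2/\xi_{n-2}$. In Definition~\ref{def:good}, replace $X_{n+1}$ by the set obtained from $\Z^d$ by thinning alone. Then $x_0$ is $(n+1)$-good with probability at least $1-p_{n+2}^2$.
\end{lemma}

\begin{proof}
By (A2), $v$ differs negligibly from $\lambda=v_{x_0}$ on $B(x_0,3L_{n+1})$. Start from the system of Lemma~\ref{lem:initial}, with $L=L_{n+1}$. It is at stage $i_n$. Apply Corollary~\ref{cor:cycle} with $M=10^4d/\vartheta$. The result is strictly $\lambda^{100}$-spread and satisfies $\Sob_6(C\lambda^{-2})$, so cycles can be run. Continue as in the proof of Lemma~\ref{lem:step}, with no defects to remove.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Since $v\leq1/(2\xi_0)$, there are no bad points up to level $2$. Let $n\geq2$, assume the claim at level $n$, and let $x_0$ be $(n+1)$-relevant. If all points of $B(x_0,4L_{n+1})$ are $n$-relevant, then $n\geq3$ and Lemma~\ref{lem:step} applies.

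Otherwise, (A2) gives $v\leq2/\xi_{n-2}$ on $B(x_0,8L_{n+1})$. This cube then contains no relevant points of level less than $n$. So Lemma~\ref{lem:direct}, one level lower, shows that each point of $B(x_0,4L_{n+1})$ is $n$-bad with probability at most $p_{n+1}^2$. (For $n=2$ no point is $n$-bad.) If none of them is $n$-bad, then $X_{n+1}\cap B(x_0,L_{n+1})$ is obtained by thinning alone. Using Lemma~\ref{lem:direct} again,
\[
\PP(x_0\text{ is $(n+1)$-bad})\leq(9L_{n+1})^dp_{n+1}^2+p_{n+2}^2\leq p_{n+1}.\qedhere
\]
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm1}}
The assumptions are invariant under translations, so we may take $x=0$. By Proposition~\ref{prop:main}, with probability at least $1-\sum_nr_{n+1}^dp_n\geq1-\eps$, there is for no $n$ an $n$-bad point within $r_{n+1}/10$ of the origin. On this event the origin belongs to every $X_n$, and it is $n$-good for all large $n$.

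The witness at the origin has $|G_{00}-m|\leq\eps_0$, and $W=V$ on $B(0,r_n-1)\setminus\{0\}$. Revealing the origin changes $G_{00}$ by $O(\lambda_0)$, by \eqref{reveal}. Since $\eta>0$ is fixed and $r_n\to\infty$, the resulting entries converge to $\langle\delta_0,(H-z)^{-1}\delta_0\rangle$. This proves \eqref{locallaw}.

From now on $G$ denotes the resolvent of $H$. Its entries have finite boundary values for almost every $(E,\omega)$. We may assume that $\eps$ is small. Then \eqref{locallaw} and Fatou's lemma give
\begin{equation}\label{positive}
\PP(\im G_{00}(E+\I0)>0)>0\qquad\text{for almost every }E\in I .
\end{equation}
The spectral statement follows from the next lemma. It is a version of a result of Jak\v{s}i\'c and Last \cite{JL}, and we include the short proof.

\begin{lemma}\label{lem:pure}
Assume \textup{(A1)} and $v>0$. Suppose that \eqref{positive} holds for $H$, or for an operator whose potential differs from that of $H$ on a finite set. Then almost surely $I\subset\sigma_{\rm ac}(H)$ and $H$ has no singular spectrum in $I$.
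\end{lemma}

\begin{proof}
The set $\Sigma=\{E:\im G_{yy}(E+\I0)>0\text{ for some }y\}$ is an essential support of the absolutely continuous spectrum. Up to null sets, it is invariant under finite rank perturbations. Apply Kolmogorov's zero-one law to its measure in rational intervals. It follows that $\Sigma$ is almost surely deterministic up to null sets. By \eqref{positive}, it contains almost every point of $I$.

Fix $x$. No $G_{xy}$ vanishes identically, because its leading coefficient at infinity counts shortest paths. So its boundary values are nonzero almost everywhere. If $s$ is added to the potential at $y$, then $G_{xx}$ becomes
\[
G_{xx}-sG_{xy}^2/(1+sG_{yy}).
\]
When $\im G_{yy}>0$ and $G_{xy}\neq0$, this runs through a circle in the closed upper half-plane. It is then real for at most one $s$. Since $\omega_y$ has a density, we conclude that almost surely $\im G_{xx}(E+\I0)>0$ for almost every $E\in I$.

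The set of $E\in I$ where $G_{xx}(E+\I0)$ is finite and has positive imaginary part does not depend on $\omega_x$. It carries no singular part of the spectral measure of $\delta_x$. Its complement in $I$ is a null set. By spectral averaging in $\omega_x$ \cite{SW}, this complement almost surely has spectral measure zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
Fix $I$. Choose $\lambda\leq\lambda_0$ smaller than all values of $v$ on the finite exceptional set. Replace $v$ by $\min(v,\lambda)$, and replace $U$ by zero where $v>\lambda$. This changes the potential at finitely many sites. The new potential satisfies (A2) and (A3) everywhere. So \eqref{positive} holds for the new operator, and Lemma~\ref{lem:pure} applies to $H$. Now exhaust $(-2d,2d)$ by countably many intervals $I$. Finally, $\sigma_{\rm ess}(H)=[-2d,2d]$ because the potential tends to zero. \qed

\appendix
\section{The initial system}

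\begin{lemma}\label{lem:initial}
Let $\Lambda=B(x_0,3L)$ and $X=B(x_0,L)$. Suppose that $v$ differs negligibly from a constant $\lambda\leq\lambda_0$ on $\Lambda$, that $L\geq\lambda^{-10}$, and that $\delta=\lambda^{\vartheta/(100d)}$ is small. Then there is a tuned system with active set $X$, in which every site of $\Lambda$ is a probe, such that $|g-m|\leq\eps_0/4$ and $\re\Psi\geq2/5$. It is $\delta$-spread, satisfies $\Res(\delta,\delta^2)$ and $\Sob_6(C\lambda^{-2})$, has range $\lambda^{-3}$, and is $\lceil1/\lambda\rceil$-connected.
\end{lemma}

\begin{proof}
The kernel of $\e^{-\I tH_0}$ has modulus $\prod_i|\mathsf J_{y_i}(2t)|$. The Bessel functions satisfy $|\mathsf J_k(t)|\lesssim\min(1,|t^2-k^2|^{-1/4})$, so $\|\mathsf J_k\|_{L^3}\lesssim(1+|k|)^{-1/6}$. Since $d\geq3$, H\"older's inequality gives
\begin{equation}\label{freedecay}
|(H_0-\zeta)^{-1}(0,y)|\lesssim(1+|y|)^{-1/6},\qquad\im\zeta>0 .
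\end{equation}
It also shows that $m$ is uniformly continuous on the closed upper half-plane. By Brouwer's theorem, there is $\bar g$ with
\[
\bar g=m(\zeta),\qquad\zeta=z+\lambda^2\bar g,\qquad|\bar g-m(z)|\leq\eps_0/8 .
\]
Put $\bar G=(H_0-\zeta)^{-1}$, $\rho=\im\bar g$ and $\gamma=\lambda^2\rho$.

Take $g_y=\bar g$ on $\Lambda$. By (A3), $U+W=-\lambda^2\bar g+O(\lambda^{2+\vartheta})$. Every site is damped at a rate $\gtrsim\lambda^2$. The Combes--Thomas estimate therefore gives the range, and it shows that the boundary of $\Lambda$ has a negligible effect on $X$. By Lemmas~\ref{lem:change} and~\ref{lem:tune}, it suffices to check the other properties for $\bar G$, with room for errors $\lessapprox\lambda^\vartheta$.

\emph{The matrix $\Psi$.}
Let $h(k)=2\sum_i\cos k_i$ and $a(k)=1/(h(k)-\zeta)$, and use normalized measure on the torus. The kernel $\bar G_{xy}^2$ has the symbol $\int a(k)a(k+q)\,\rd k$. Since $\im a>0$, the real part of this symbol is at most
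\[
\int(\re a)^2\,\rd k=\frac{\rho}{2\im\zeta}+\frac12\re m'(\zeta).
\]
By uniform continuity and Cauchy's estimate, $\im\zeta\,|m'(\zeta)|\to0$ as $\lambda_0\to0$. As $\im\zeta\geq\lambda^2\rho$, we get $\re\Psi\geq1/2-o(1)$.

\emph{The matrix $D$.}
For $\bar G$, the matrix $D$ is the restriction to $X$ of $\gamma\rho(1-P)$, where $P$ is convolution with $p(y)=\gamma|\bar G_{0y}|^2/\rho$. We claim that, for $q\in[-\pi,\pi]^d$,
\begin{equation}\label{symbol}
1-\hat p(q)=\frac{\eta}{\eta+\gamma}+\frac{\gamma}{2\rho}\int|a(k+q)-a(k)|^2\,\rd k\gtrsim\min(1,|q|^2/\gamma^2).
\end{equation}
We may assume that $\eta\leq\gamma$ and $|q_1|=|q|$. Consider the set where
\[
\Big|\re\zeta-2\sum_{i\geq2}\cos k_i\Big|\leq2-c,\qquad|h(k)-\re\zeta|\leq\gamma .
\]
It has measure $\asymp\gamma$, is symmetric under $k_1\mapsto-k_1$, and consists of $k_1$-intervals of length $\asymp\gamma$ on which $|\sin k_1|\gtrsim1$. Put $h_q(k)=h(k+q)-h(k)$. On this set the integrand is $\gtrsim\gamma^{-2}\min(1,|h_q|^2/\gamma^2)$. The reflection changes $h_q$ by $4\sin k_1\sin q_1$, which proves \eqref{symbol} when $|q_1|\leq\pi-\gamma$. In the remaining case $\partial_1h_q=4\sin k_1+O(\gamma)$, so $|h_q|\gtrsim\gamma$ on half of each interval. This proves the claim.

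In particular $D(f)\gtrsim\gamma\|\nabla f\|^2$, which gives the Sobolev inequality. Declare $x\neq y$ to be close if $|x-y|\leq R=\lambda^{-1/(10d)}$. By \eqref{freedecay}, all other off-diagonal entries are $O(R^{-1/6})$. The close pairs have energy $O(\gamma^2R^{d+2}\|\nabla f\|^2)$, and $\lambda^2R^d$ is much smaller than $\delta^4$. So the system is $\delta$-spread.

For the resistance bound, note that $D^{-1}$ is bounded by the restriction of
\[
(\gamma\rho)^{-1}\big(1+P+P^2(1-P)^{-1}\big).
\]
The part of $P$ with $|x-y|\leq R$ has norm $O(\gamma R^d)$. The other entries of $P$ are $O(\gamma R^{-1/3})$. By \eqref{symbol} and $d\geq3$, the entries of the last term are at most
\[
\int\frac{\hat p(q)^2}{1-\hat p(q)}\,\rd q\lesssim\|p\|_2^2+\gamma^d\lesssim\gamma R^{-1/3}.
\]
This gives $\Res(C\gamma R^d,CR^{-1/3})$, which is stronger than required.

\emph{Connectivity.}
For nearest neighbors, $2d\,\bar G_{xy}=1+\zeta m(\zeta)$. This has modulus at least $c$: it is close to $1$ when $E$ is close to $0$, and otherwise its imaginary part is bounded away from zero. So neighboring sites of $X$ are linked, and the boundary sites of $X$ are sinks.
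\end{proof}

\end{document}
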